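\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PW}{\mathrm{PW}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Generic sampling above the Nyquist density]{Generic sampling above the Nyquist density in shift-invariant spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Nonuniform sampling, relevant sampling, shift-invariant spaces, Beurling density, Fekete points.}
\subjclass[2020]{94A20, 42C15, 46E22.}

\begin{abstract}
We study nonuniform sampling in spaces $V\subset L^2(\R^n)$ with a unique continuation property. They include the bandlimited functions with an arbitrary compact spectrum, finitely generated shift-invariant spaces with analytic generators, and the Bargmann--Fock space. In several variables, Landau's necessary density condition is far from sufficient. We prove that it is generically sufficient: \emph{every} relatively separated set whose lower density exceeds the Nyquist density becomes a sampling set after its points are moved by arbitrarily small amounts, and the perturbations that achieve this are open and dense in $\ell^\infty$. For bandlimited functions we also prove the corresponding theorem on interpolation. It follows that universal sampling sets are generic, and that slightly corrected random points yield relevant sampling at any rate above the Nyquist rate.
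\end{abstract}

\maketitle

\section{Introduction}

A signal from a space $V\subset L^2(\R^n)$ can be recovered stably from its values on a set $X$ when there are constants $A,B>0$ with
\begin{equation}\label{eq:samp}
A\|f\|_2^2\le\sum_{x\in X}|f(x)|^2\le B\|f\|_2^2\qquad(f\in V).
\end{equation}
One then calls $X$ a \emph{sampling set} for $V$. The standard models for $V$ are the space $\PW_S$ of functions with spectrum in $S\subset\R^n$, and the shift-invariant space $V(\Phi)$ spanned by the integer translates of $\Phi=(\varphi_1,\dots,\varphi_r)$; see \cite{AG}. Each has a Nyquist density $d$, its number of degrees of freedom per unit volume. It equals $|S|$ for $\PW_S$, and $r$ for $V(\Phi)$ if the translates form a Riesz basis. By Landau's theorem \cite{La} and its extensions \cite{RS,FGHKR}, the lower Beurling density of a sampling set is at least $d$.

In one variable this condition is sometimes almost sufficient. A separated set of lower density greater than $d$ is a sampling set if $S$ is an interval \cite{Be}, or if $\Phi$ is a Gaussian \cite{GRS}. In several variables nothing of the kind holds, because zero sets are hypersurfaces and carry discrete sets of any density. For example, $2\Z\times\varepsilon\Z$ is not a sampling set for $\PW_{[-1/2,1/2]^2}$, however small $\varepsilon$ is. One would like to know whether such examples are accidents, or whether there are robust obstructions other than density.

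Bass and Gr\"ochenig approached the multivariate problem by choosing the points at random \cite{BG1,BG2,BG3}. They found that the natural random models fail on $\R^n$, since somewhere they produce a large hole or a large patch close to a zero set. They therefore confined the points to the cube $C_R=[-R/2,R/2]^n$, and the signals to
\[
V_{R,\delta}=\Big\{f\in V:\ \int_{C_R}|f|^2\ge(1-\delta)\|f\|_2^2\Big\},
\]
where $O(R^n\log R)$ samples suffice. F\"uhr and Xian \cite{FX} carried this \emph{relevant sampling} over to finitely generated shift-invariant spaces. Random periodic sets give global estimates with logarithmic oversampling \cite{ACR}.

Sampling sets of density close to $d$ are known from special constructions. These use perturbations of the integers \cite{OU}, quasicrystals \cite{MM}, Fekete points \cite{GHOR}, or the solution of the Kadison--Singer problem \cite{BV}. For multivariate Gaussians there are also results on particular classes of lattices \cite{LW,RUZ}, and some lattices of supercritical density carry no Gabor frame with a Schwartz window \cite{DLT}. To our knowledge, no previous result applies in several variables to an arbitrary prescribed set of density greater than $d$.

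We prove that for a large class of spaces, in every dimension, \emph{density is the only obstruction to sampling that survives small perturbations}. Any relatively separated set of lower density greater than $d$ can be turned into a sampling set by moving each point by at most $\eta$, for any $\eta>0$. No periodicity, convexity or arithmetic condition is imposed.

The proof has two steps. First we let most of the points maximize a regularized determinant, each within its own small neighbourhood. If the resulting samples missed a localized function, then chains of exchanges would produce an exponentially growing family of points inside a ball of polynomially growing radius. Second, we use the remaining points to control the functions that are spread out. The first step combines Fekete points with the augmenting path method of matching theory. Exchanges along cycles were used for determinant maximization by Brown, Laddha, Pittu, Singh and Tetali \cite{BLPST}, and Lemma~\ref{lem:cycle} is a crude version of their idea. The second step is a halving argument based on the theorem of Marcus, Spielman and Srivastava \cite{MSS}, as in \cite{NOU,Bo}.

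Section 2 contains the assumptions, the results and the examples. Section 3 introduces the Fekete configurations, and Section 4 uses them to sample finite-dimensional subspaces. The main theorem is proved in Section 5, and its counterpart for interpolation in Section 6.

\section{Statement of the main result}

Sets of points are understood as indexed families, so repetitions are allowed. A family $\Lambda$ is \emph{relatively separated} if its covering index
\[
N_0(\Lambda)=\sup_{k\in\Z^n}\#\big(\Lambda\cap(k+[0,1)^n)\big)
\]
is finite. Its lower Beurling density is
\[
D^-(\Lambda)=\liminf_{R\to\infty}\ \inf_{x\in\R^n}R^{-n}\,\#\big(\Lambda\cap(x+C_R)\big),
\]
and $D^+(\Lambda)$ is defined with $\limsup$ and $\sup$. For $u\in\ell^\infty(\Lambda;\R^n)$ we write $\Lambda+u=(\lambda+u_\lambda)_{\lambda\in\Lambda}$. This family is again relatively separated and has the same densities. The closed ball of radius $t$ about $x$ is denoted by $B(x,t)$.

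\subsection{Assumptions and main theorem}

Let $V$ be a closed subspace of $L^2(\R^n)$ consisting of continuous functions, and fix $0<\gamma\le1$. We say that a nonzero $f\in V$ \emph{peaks} at $x$ if
\[
|f(y)|\le|f(x)|\,e^{|y-x|^\gamma}\qquad\text{for all }y\in\R^n .
\]
A function peaks wherever its modulus is maximal. Since $t\mapsto t^\gamma$ is subadditive, it also peaks at every maximum of $|f(x)|e^{-\dist(x,E)^\gamma}$, for any nonempty finite set $E$.

We make three assumptions on $V$.
\begin{enumerate}
\item[(A.1)] {\bf [Plancherel--P\'olya inequality]} There is a constant $C_1$ such that, for every relatively separated $\Lambda$, every $u$ with $\|u\|_\infty\le t\le1$ and every $f\in V$,
\begin{align*}
\sum_{\lambda}|f(\lambda)|^2&\le C_1^2N_0(\Lambda)\|f\|_2^2,\\
\sum_{\lambda}\big(|f(\lambda+u_\lambda)|-|f(\lambda)|\big)^2&\le C_1^2N_0(\Lambda)\,t^2\|f\|_2^2 .
\end{align*}
In particular $\|f\|_\infty\le C_1\|f\|_2$, and $f$ vanishes at infinity.
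\item[(A.2)] {\bf [Unique continuation]} For all $\rho,\eta>0$ there are a finite set $U\subset B(0,\eta)$ and a constant $C_2\ge1$ such that
\[
|f(x)|\le C_2\max_{y\in z+U}|f(y)|
\]
whenever $f\in V$ peaks at $x$ and $|z-x|\le\rho$.
\item[(A.3)] {\bf [Local dimension]} There is a number $d\ge0$ with the following property. If $D>d$ and $L$ is large enough, then for every cube $Q$ of side $L$ there is a subspace $V_Q\subset V$ of codimension at most $DL^n$, no element of which peaks in $Q$.
\end{enumerate}

\begin{thm}\label{thm:main}
Assume (A.1)--(A.3), and let $\Lambda$ be any relatively separated family with $D^-(\Lambda)>d$. For every $\eta>0$ there is a perturbation $u$ with $\|u\|_\infty\le\eta$, taking finitely many values, such that $\Lambda+u$ is a sampling set for $V$. Moreover,
\[
\{u:\ \Lambda+u\text{ is a sampling set for }V\}
\]
is open and dense in $\ell^\infty(\Lambda;\R^n)$.
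\end{thm}

\subsection{Spaces fulfilling the assumptions of Theorem \ref{thm:main}}

All three assumptions follow from an expansion into localized analytic atoms. The atoms need not belong to $V$.

\begin{prop}\label{prop:atoms}
Let $V\subset L^2(\R^n)$ be a closed subspace, and let $0<\gamma<\gamma'\le1$. Suppose that for every $D>d$ there are a relatively separated family $(p_j)$ of upper density less than $D$, continuous functions $\varphi_j,\psi_j$, and constants $C,t>0$ such that:
\begin{enumerate}
\item[(i)] $f=\sum_j\langle f,\psi_j\rangle\varphi_j$ for all $f\in V$, and $|\psi_j(x)|\le Ce^{-|x-p_j|^{\gamma'}}$;
\item[(ii)] for each $x\in\R^n$ there is a unimodular function $\omega_x$ such that every $\omega_x\varphi_j$ extends holomorphically to the complex ball of radius $t$ about $x$, and is bounded there by $Ce^{-|x-p_j|^{\gamma'}}$.
\end{enumerate}
Then (A.1)--(A.3) hold.
\end{prop}

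\begin{proof}
Put $c_j=\langle f,\psi_j\rangle$ and $f^\sharp(x)=\sum_j|c_j|e^{-|x-p_j|^{\gamma'}}$. By (ii), $\omega_xf$ extends holomorphically to the complex ball about $x$, with the bound $Cf^\sharp(x)$. By Cauchy's estimates, $|f|$ is bounded and Lipschitz on $B(x,1)$ with constant $C'f^\sharp(x)$. Schur's test gives $\|c\|_2\le C'\|f\|_2$ and $\sum_\lambda f^\sharp(\lambda)^2\le C'N_0(\Lambda)\|c\|_2^2$. This proves (A.1).

Now let $f$ peak at $x$, with $|f(x)|=1$. Then
\begin{equation}\label{eq:coeff}
|c_j|\le C'e^{|p_j-x|^\gamma},\qquad f^\sharp(y)\le C'e^{|y-x|^\gamma}.
\end{equation}
Near each real point $y$ we have $|f|^2=(\omega_yf)\overline{(\omega_yf)}$. So $|f|^2$ extends holomorphically to the tube $|\operatorname{Im}z|<t$, and by \eqref{eq:coeff} the functions $|f|^2(x+\cdot)$ form a normal family there. Take increasing finite sets $U_k$ whose union is dense in $B(0,\eta)$. If (A.2) failed for each of them, a limit of such functions would equal $1$ at the origin and vanish on a real ball. This is impossible.

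For (A.3), let $V_Q$ consist of those $f\in V$ with $c_j=0$ whenever $\dist(p_j,Q)\le w$. If $f\in V_Q$ peaks at $x\in Q$ and $|f(x)|=1$, then \eqref{eq:coeff} gives
\[
1\le C'\sum_{|p_j-x|>w}e^{|p_j-x|^\gamma-|p_j-x|^{\gamma'}} ,
\]
which is false once $w$ is large. For such a fixed $w$ and all large $L$, the codimension of $V_Q$ is at most $DL^n$.
\end{proof}

We write $\pi(x,\xi)g(t)=e^{2\pi i\xi\cdot t}g(t-x)$ and $\mathcal V_gf(z)=\langle f,\pi(z)g\rangle$.

\begin{cor}\label{cor:examples}
The assumptions (A.1)--(A.3) hold in each of the following cases.
\begin{enumerate}
\item[(a)] $V=\PW_S$ and $d=|S|$, where $S\subset\R^n$ is any compact set.
\item[(b)] $V=V(\Phi)$ and $d=r$, where the integer translates of $\varphi_1,\dots,\varphi_r$ form a Riesz sequence, and each $\varphi_i$ extends holomorphically to a tube $|\operatorname{Im}z|<t$ with $|\varphi_i(z)|\le Ce^{-|\operatorname{Re}z|^b}$ for some $b>0$.
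\item[(c)] $n$ is even, $V=\mathcal V_g\big(L^2(\R^{n/2})\big)$ and $d=1$, where $\|g\|_2=1$ and both $g$ and $\widehat g$ decay exponentially. For Gaussian $g$ this is the Bargmann--Fock space in $n/2$ complex variables.
\end{enumerate}
\end{cor}

\begin{proof}
By a \emph{bump} we mean a real, compactly supported function $\chi$ with $|\partial^\alpha\chi|\le C^{|\alpha|+1}(\alpha!)^{4/3}$. Cutoff functions and partitions of unity can be made of bumps \cite[Sections 1.3--1.4]{Ho}. The inverse Fourier transform $\check\chi$ is entire, and is $O(e^{-c|\operatorname{Re}z|^{3/4}})$ for $|\operatorname{Im}z|\le1$. In (a) and (c) we take $\gamma=1/2$ and $\gamma'=2/3$.

(a) Cover $S$ by finitely many open cubes $W_l$, with sides $b_l$ and total volume less than $D$. Choose bumps $\chi_l,\tilde\chi_l$ supported in $W_l$, with $\sum_l\chi_l=1$ on $S$ and $\tilde\chi_l=1$ on $\supp\chi_l$. Then $\widehat f=\sum_l\tilde\chi_l\cdot(\chi_l\widehat f\,)$. Expanding $\chi_l\widehat f$ in a Fourier series on $W_l$ gives (i). Up to constants, the $\psi_j$ and $\varphi_j$ are the translates by $b_l^{-1}\Z^n$ of the inverse Fourier transforms of $\chi_l$ and $\tilde\chi_l$. The centres have density $\sum_l|W_l|<D$, and (ii) holds with $\omega_x=1$.

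(b) Take $\gamma<\gamma'<\min(b,1)$. The entries of the Gram matrix of the translates are summable against $e^{|k|^{\gamma'}}$. The same holds for its inverse, by Wiener's lemma for subexponential weights \cite{Gr}. So the dual generators are $O(e^{-|x|^{\gamma'}})$, and the biorthogonal expansion satisfies (i) and (ii).

(c) Let $b>1$. Take bumps $\chi,\tilde\chi$ supported in a cube of side $b$, with $\sum_k\chi(\cdot-k)=1$ and $\tilde\chi=1$ on $\supp\chi$. As in (a),
\[
f=b^{-n/2}\sum_{p\in\Z^{n/2}\times b^{-1}\Z^{n/2}}\langle f,\pi(p)\chi\rangle\,\pi(p)\tilde\chi .
\]
The centres have density $b^{n/2}$, which can be made arbitrarily close to $1$. Apply the isometry $\mathcal V_g$ to this expansion. Up to a constant phase and a unimodular factor independent of $p$, the function $w\mapsto\mathcal V_g(\pi(p)\tilde\chi)(x+w)$ equals $\mathcal V_g(\pi(p-x)\tilde\chi)(w)$. Since $g$ extends holomorphically to a tube on which it decays exponentially, the latter function is holomorphic for small complex $w$, and is $O(e^{-c|p-x|^{3/4}})$ there. The same estimate holds with $\chi$ in place of $\tilde\chi$.
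\end{proof}

\begin{rem}
The threshold is sharp in all three cases. If $D^-(\Lambda)<d$, then no $\Lambda+u$ is a sampling set. For (a) and (c) see \cite{La,RS}. For (b), take a large cube containing too few points, and count the coefficients supported well inside it. We make no claim when $D^-(\Lambda)=d$.

Our hypotheses are stronger than those of \cite{FX}, and some form of unique continuation is indispensable. For a compactly supported generator, a single large gap in $\Lambda$ defeats all small perturbations, whatever the density.
\end{rem}

\subsection{Interpolation, universality and random points}

A family $X$ is \emph{interpolating} for $V$ if $f\mapsto(f(x))_{x\in X}$ maps $V$ onto $\ell^2(X)$. For bandlimited functions, Landau's second necessary condition $D^+(X)\le|S|$ is generically sufficient as well.

\begin{thm}\label{thm:interp}
Let $S\subset\R^n$ be bounded and open, and let $\Lambda$ be relatively separated with $D^+(\Lambda)<|S|$. Then the set of $u$ for which $\Lambda+u$ is interpolating for $\PW_S$ is open and dense in $\ell^\infty(\Lambda;\R^n)$.
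\end{thm}

The universal sets of Olevskii and Ulanovskii \cite{OU} thus turn out to be typical.

\begin{cor}
Let $\Lambda\subset\R^n$ be relatively separated. For all $u$ in a dense $G_\delta$ subset of $\ell^\infty(\Lambda;\R^n)$, the family $\Lambda+u$ is a sampling set for every $\PW_S$ with $S$ compact and $|S|<D^-(\Lambda)$. It is also interpolating for every $\PW_S$ with $S$ bounded, open and $|S|>D^+(\Lambda)$.
\end{cor}

\begin{proof}
Sampling passes to smaller spectra, and interpolation to larger ones. So it suffices to consider the countably many finite unions of rational cubes. Apply Theorems \ref{thm:main} and \ref{thm:interp} and Baire's theorem.
\end{proof}

In relevant sampling, a small correction of the random points removes the logarithm and reaches the Nyquist rate, with constants that do not depend on $R$.

\begin{cor}\label{cor:random}
Assume (A.1)--(A.3), and let $D>d$ and $\epsilon,\eta>0$. There are $A,B,\delta,c>0$ such that the following holds for all large $R$. Draw $s=\lceil DR^n\rceil$ points independently and uniformly from $C_R$. With probability at least $1-e^{-cR^n}$, one can discard some of them, move the others by at most $\eta$, and add at most $\epsilon R^n$ new points, so that the resulting family $X$ has at most $s$ points and satisfies \eqref{eq:samp} for all $f\in V_{R,\delta}$.
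\end{cor}

\begin{rem}
Theorem \ref{thm:main} is consistent with the negative results of \cite{BG2}. Suppose that a lattice $\Lambda$ is not a sampling set for $\PW_S$, and that the $u_\lambda$ are i.i.d.\ and uniform in a ball about $0$. Then $\Lambda+u$ almost surely contains arbitrarily large, almost unperturbed patches, so it is not a sampling set either. Dependent perturbations do succeed if $D^-(\Lambda)>|S|$. For a suitable finite set $U\subset B(0,\eta)$ and suitable $A>0$, the $u\in U^\Lambda$ that give the lower bound $A$ form a nonempty, compact, shift-invariant set. This set carries an invariant probability measure. So there is an arbitrarily small \emph{stationary} random perturbation of $\Lambda$ that is almost surely a sampling set on all of $\R^n$, with deterministic bounds.
\end{rem}

\section{The Fekete configuration associated to $V$ and $\Lambda$}

In this section we fix a finite-dimensional subspace $H\subset V$, a relatively separated family $\Lambda_1$, a finite set $U\subset B(0,1)$, and a number $\kappa>0$. A \emph{configuration} is a choice $X=(x_\lambda)$ of points $x_\lambda\in\lambda+U$, $\lambda\in\Lambda_1$. To each configuration we associate the operator
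\[
T_X:H\to H\oplus\ell^2(\Lambda_1),\qquad T_Xf=\big(\sqrt\kappa\,f,\ (f(x_\lambda))_{\lambda}\big).
\]
By (A.1), $\det T_X^*T_X$ is continuous on the compact space of configurations. We fix a maximizer $X$, call it a \emph{Fekete configuration}, and write $T=T_X$ and $M=T^*T$.

Let $e_\lambda$ be the unit vectors of $\ell^2(\Lambda_1)$, and let $\Pi=TM^{-1}T^*$ be the orthogonal projection onto the range of $T$. The functions $g_\lambda=M^{-1}T^*e_\lambda\in H$ satisfy $Tg_\lambda=\Pi e_\lambda$. They are approximate Lagrange functions, with error $\beta_\lambda=\|e_\lambda-Tg_\lambda\|$. Explicitly,
\begin{equation}\label{eq:beta}
\beta_\lambda^2=\kappa\|g_\lambda\|_2^2+\sum_{\mu\in\Lambda_1}|g_\lambda(x_\mu)-\delta_{\lambda\mu}|^2>0 .
\end{equation}

Given $0<\tau\le1$, we call $\mu\ne\lambda$ a \emph{$\tau$-successor} of $\lambda$ if
\[
|g_\lambda(y)-g_\lambda(x_\mu)|\ge\tau\qquad\text{for some }y\in\mu+U .
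\]
Informally, the point $x_\mu$ can then be moved so as to take over the task of $x_\lambda$. To control chains of such moves we need a lemma on matrices.

\begin{lemma}\label{lem:cycle}
Let $(a_{ij})$ be a complex $p\times p$ matrix whose principal minors all have modulus at most $1$. Then $|a_{i_1i_2}a_{i_2i_3}\cdots a_{i_ki_1}|\le(2p)^{k^2}$ for all distinct indices $i_1,\dots,i_k$.
\end{lemma}

\begin{proof}
We use induction on $k$; the case $k=1$ is clear. Label the cycle by $\Z/k\Z$, and suppose that its product has modulus $t^k$ with $t>(2p)^k$. Conjugation by a diagonal matrix preserves principal minors and cycle products, so we may assume $|a_{i,i+1}|=t$ for all $i$.

For $j\ne i+1$, the entry $a_{ij}$ and the arc $j\to j+1\to\dots\to i$ form a cycle of some length $l<k$. Hence
\[
|a_{ij}|\le(2p)^{l^2}t^{1-l}=t\big((2p)^l/t\big)^l\le t/(2p).
\]
So the $k\times k$ submatrix on the cycle has the form $t(P+E)$, with $P$ unitary and $\|E\|\le1/2$. Its determinant has modulus at least $(t/2)^k>1$, a contradiction.
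\end{proof}

Put $\Theta_p=(2p+4)^{(p+2)^2}$. Only the bound $\log\Theta_p=O(p^2\log p)$ will matter.

\begin{lemma}\label{lem:chain}
Let $0\le k\le p$, and let $\mu_0,\dots,\mu_k\in\Lambda_1$ be such that each $\mu_i$, $i\ge1$, is a $\tau$-successor of $\mu_{i-1}$. Then, for all $h\in H$ and $y\in\mu_0+U$,
\[
\beta_{\mu_k}\,|h(y)-h(x_{\mu_0})|\le\tau^{-p}\,\Theta_p\,\|Th\| .
\]
\end{lemma}

\begin{proof}
After removing loops we may assume that the $\mu_i$ are distinct. We also assume $\|Th\|=1$. Put $y_0=y$, and for $i\ge1$ let $y_i\in\mu_i+U$ witness the successor relation. Write $\Delta_if=f(y_i)-f(x_{\mu_i})$.

The unit vector $b=(e_{\mu_k}-\Pi e_{\mu_k})/\beta_{\mu_k}$ is orthogonal to the range of $T$, and $\langle e_{\mu_k},b\rangle=\beta_{\mu_k}$. For $t\in\mathbb C$ define $T_tf=Tf+\bar t\,\langle f,Mh\rangle\, b$. Then
\begin{gather*}
T_t^*T=M,\qquad \det T_t^*T_t=(1+|t|^2)\det M,\\
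M^{-1}T_t^*e_\lambda=g_\lambda+t\langle e_\lambda,b\rangle h .
\end{gather*}
For $I\subset\{0,\dots,k\}$, let $Y$ be the configuration obtained by replacing $x_{\mu_i}$ with $y_i$ for all $i\in I$. Then $T_Yf=Tf+\sum_{j\in I}(\Delta_jf)e_{\mu_j}$, and so
\[
M^{-1}T_t^*T_Yf=f+\sum_{j\in I}(\Delta_jf)\big(g_{\mu_j}+t\langle e_{\mu_j},b\rangle h\big).
\]
The determinant of this operator is $\det(K_{ij}+t\,\alpha_i\sigma_j)_{i,j\in I}$, where
\[
K_{ij}=\delta_{ij}+\Delta_ig_{\mu_j},\qquad\alpha_i=\Delta_ih,\qquad\sigma_j=\langle e_{\mu_j},b\rangle .
\]
The Cauchy--Schwarz inequality in the exterior power and the maximality of $X$ give
\[
|\det T_t^*T_Y|^2\le\det T_t^*T_t\cdot\det T_Y^*T_Y\le(1+|t|^2)(\det M)^2 .
\]
With the subscript $I$ denoting restriction to $I$, this says that
\[
\left|\det K_I-t\det\begin{pmatrix}K_I&\alpha_I\\ \sigma_I^T&0\end{pmatrix}\right|\le\sqrt{1+|t|^2}.
\]
Taking $t=0$ and $t\to\infty$, we see that all principal minors of $\left(\begin{smallmatrix}K&\alpha\\ \sigma^T&0\end{smallmatrix}\right)$ have modulus at most $1$. Lemma \ref{lem:cycle} now gives
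\[
|\alpha_0\,\sigma_k\,K_{k,k-1}\cdots K_{1,0}|\le\Theta_p .
\]
Since $\sigma_k=\beta_{\mu_k}$ and $|K_{i,i-1}|\ge\tau$, the claim follows.
\end{proof}

\section{Sampling in finite-dimensional subspaces}

We partition $\R^n$ into half-open cubes of side $L$, called \emph{cells}. Throughout this section, $L,q\ge1$, $K$ and $\varepsilon>0$ are fixed, and we assume:
\begin{enumerate}
\item[(C.1)] for every cell $Q$ there is a subspace $V_Q\subset V$ of codimension at most $q$, no element of which peaks in $Q$;
\item[(C.2)] every cell contains at least $(1+\varepsilon)q+1$ and at most $K$ points of $\Lambda$.
\end{enumerate}
Let $\rho=\sqrt nL$ and $0<\eta\le1$, and take $U$ and $C_2$ from (A.2). Enlarging $U$ within $B(0,\eta)$, we may assume $\#U=2^a$ for an integer $a$.

We set aside one point of $\Lambda$ from each cell. These points form $\Lambda_0$, and we put $\Lambda_1=\Lambda\setminus\Lambda_0$. All constants in this section depend only on $V,L,q,K,\varepsilon,\eta$ and the parameters named. In particular, they do not depend on $H$.

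The next theorem is the core of the proof. It says that a normalized function with very small samples on a Fekete configuration must be small at every point.

\begin{thm}\label{thm:pointwise}
For every $0<\theta\le1$ there is $0<\kappa\le1$ such that, for every finite-dimensional $H\subset V$, the Fekete configuration over $\Lambda_1$ satisfies
\[
\|f\|_\infty^2\le\theta\Big(\|f\|_2^2+\kappa^{-1}\sum_{\lambda\in\Lambda_1}|f(x_\lambda)|^2\Big)\qquad(f\in H).
\]
\end{thm}

\begin{proof}
For an integer $p$, put
\begin{gather*}
m=\tfrac12(1+\varepsilon)^p,\qquad\tau=\frac1{13\,C_2m},\qquad w=p^{3/\gamma},\\
\Gamma=2C_2\,\theta^{-1/2}\tau^{-p}\Theta_p,\qquad\kappa=(\tau/\Gamma)^2 .
\end{gather*}
Then $\log\Gamma=O(p^2\log p)$, and $m$ grows exponentially in $p$. We can therefore fix $p$ so large that $m\ge1$, that
\begin{equation}\label{eq:w}
w^\gamma\ge\log(6C_1m\Gamma),
\end{equation}
and that every ball of radius $p(w+\rho)$ contains at most $m$ points of $\Lambda$.

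Suppose the conclusion fails. Then some $h\in H$ has $\|Th\|=\sqrt\kappa$ and $\|h\|_\infty>\sqrt\theta$. Let $\lambda_0\in\Lambda_1$ lie in a cell where $|h|$ attains its maximum. By (A.2) there is $y\in\lambda_0+U$ with $|h(y)|\ge\sqrt\theta/C_2$. Since $|h(x_{\lambda_0})|\le\sqrt\kappa\le\sqrt\theta/(2C_2)$, we get
\begin{equation}\label{eq:start}
|h(y)-h(x_{\lambda_0})|\ge\sqrt\theta/(2C_2).
\end{equation}

Define $J_0=\{\lambda_0\}$. Obtain $J_{i+1}$ from $J_i$ by adding every $\mu\in\Lambda_1$ that is a $\tau$-successor of some element of $J_i$ and satisfies $\dist(\mu,J_i)\le w+\rho$. Then $J_p\subset B(\lambda_0,p(w+\rho))$, so $\#J_p\le m$. We will show that
\begin{equation}\label{eq:growth}
\#J_{i+1}\ge(1+\varepsilon)\,\#J_i\qquad(0\le i<p).
\end{equation}
This gives $\#J_p\ge2m$, which is the desired contradiction.

By Lemma \ref{lem:chain} and \eqref{eq:start}, every $\lambda\in J_p$ satisfies $\beta_\lambda\le\Gamma\sqrt\kappa=\tau$. By \eqref{eq:beta},
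\begin{equation}\label{eq:lagrange}
\|g_\lambda\|_2\le\Gamma,\qquad|g_\lambda(x_\mu)-\delta_{\lambda\mu}|\le\tau\qquad(\lambda\in J_p,\ \mu\in\Lambda_1).
\end{equation}

Fix $i<p$. Call a cell \emph{full} if all its points from $\Lambda_1$ belong to $J_{i+1}$, and let $\nu$ be the number of full cells. By (C.2), $\#J_{i+1}\ge(1+\varepsilon)q\nu$. So \eqref{eq:growth} follows once we show $\#J_i\le q\nu$.

Suppose that $\#J_i>q\nu$. By (C.1) there is a function
\[
f=\sum_{\lambda\in J_i}c_\lambda g_\lambda,\qquad\max_\lambda|c_\lambda|=1,
\]
that belongs to $V_Q$ for every full cell $Q$. By \eqref{eq:lagrange} we have $\|f\|_\infty\le C_1m\Gamma$, and $|f(x_\lambda)|\ge1-m\tau\ge1/2$ for some $\lambda\in J_i$.

Let $x^*$ maximize $|f(x)|e^{-\dist(x,J_i)^\gamma}$. The maximum is at least $1/(2e)>1/6$. Hence $|f(x^*)|>1/6$, and \eqref{eq:w} gives $\dist(x^*,J_i)\le w$.

Since $f$ peaks at $x^*$, the cell containing $x^*$ is not full. It therefore contains a point $\mu\in\Lambda_1\setminus J_{i+1}$. As $\dist(\mu,J_i)\le w+\rho$, this point is not a $\tau$-successor of any $\lambda\in J_i$. Together with \eqref{eq:lagrange}, this shows that $|g_\lambda|\le2\tau$ on $\mu+U$ for all $\lambda\in J_i$. Now (A.2) gives
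\[
\frac16<|f(x^*)|\le C_2\max_{\mu+U}|f|\le2C_2m\tau=\frac2{13},
\]
which is false. This proves \eqref{eq:growth}.
\end{proof}

We now turn to the points that were set aside. If each of them could be replaced by its whole cluster $\lambda+U$, they would already form a sampling set.

\begin{lemma}\label{lem:clusters}
There is $0<c_0\le1$ such that
\[
\sum_{\lambda\in\Lambda_0}\sum_{y\in\lambda+U}|f(y)|^2\ge c_0\|f\|_2^2\qquad(f\in V).
\]
\end{lemma}

\begin{proof}
Let $f\neq0$ and $x\in\R^n$. Let $x'$ maximize $|f(y)|e^{-|y-x|^\gamma}$ over $y$, and let $\lambda\in\Lambda_0$ lie in the cell of $x'$. Since $f$ peaks at $x'$,
\[
|f(x)|\le e^{-|x-x'|^\gamma}|f(x')|\le C_2e^{\rho^\gamma}e^{-|x-\lambda|^\gamma}\max_{\lambda+U}|f| .
\]
Square this inequality, bound the right-hand side by its sum over all $\lambda\in\Lambda_0$, and integrate in $x$.
\end{proof}

To reduce each cluster to a single point we use the following result.

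\begin{thm}[{\cite[Theorem 1.4]{MSS}}]\label{thm:MSS}
Let $v_1,\dots,v_k$ be independent, finitely supported random vectors in a finite-dimensional Hilbert space. Suppose that $\sum_i\mathbb E\,v_iv_i^*=I$ and $\mathbb E\|v_i\|^2\le\sigma$ for all $i$. Then $\|\sum_iv_iv_i^*\|\le(1+\sqrt\sigma)^2$ with positive probability.
\end{thm}

By adding short deterministic vectors, one sees that the hypothesis $\sum_i\mathbb E\,v_iv_i^*\le I$ suffices.

\begin{lemma}\label{lem:halving}
Let $\mathcal E$ be a positive definite Hermitian form on $H$ with $\|f\|_\infty^2\le\mathcal E(f)/50$. Let $(y_i,y_i')$ be finitely many pairs of points with
\[
\sum_i\big(|f(y_i)|^2+|f(y_i')|^2\big)\le\mathcal E(f)\qquad(f\in H).
\]
Then one can choose $z_i\in\{y_i,y_i'\}$ so that $\sum_i|f(z_i)|^2\le\frac34\mathcal E(f)$ for all $f\in H$.
\end{lemma}

\begin{proof}
Use $\mathcal E$ as the inner product of $H$. Let $v_i$ be $\sqrt2$ times the reproducing kernel at $y_i$ or at $y_i'$, each with probability $1/2$. Theorem \ref{thm:MSS} applies with $\sigma=1/25$, and $\frac12\left(\frac65\right)^2<\frac34$.
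\end{proof}

\begin{thm}\label{thm:finite}
There is $A>0$ such that, for every finite-dimensional $H\subset V$, some $u\in U^\Lambda$ satisfies
\[
\sum_{\lambda\in\Lambda}|f(\lambda+u_\lambda)|^2\ge A\|f\|_2^2\qquad(f\in H).
\]
\end{thm}

\begin{proof}
Apply Theorem \ref{thm:pointwise} with $\theta=4^{-a}c_0/100$. This fixes $\kappa$ and the points $x_\lambda$ for $\lambda\in\Lambda_1$. Since $H$ is finite-dimensional, Lemma \ref{lem:clusters} holds on $H$ with a finite subset $F\subset\Lambda_0$ in place of $\Lambda_0$, and with $c_0/2$ in place of $c_0$. The form
\[
\mathcal E_0(f)=\kappa^{-1}\sum_{\lambda\in\Lambda_1}|f(x_\lambda)|^2+\sum_{\lambda\in F}\sum_{y\in\lambda+U}|f(y)|^2
\]
then satisfies
\[
\mathcal E_0(f)\ge\frac{c_0}2\Big(\|f\|_2^2+\kappa^{-1}\sum_{\lambda\in\Lambda_1}|f(x_\lambda)|^2\Big)\ge50\cdot4^a\,\|f\|_\infty^2 .
\]
Split each cluster $\lambda+U$, $\lambda\in F$, into pairs, and delete the points chosen by Lemma~\ref{lem:halving}. The remaining form $\mathcal E_1$ satisfies $\mathcal E_1\ge\mathcal E_0/4$. The factor $4^a$ allows us to perform this step $a$ times.

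At the end each cluster contains a single point $x_\lambda$, and $\mathcal E_a(f)\ge4^{-a}(c_0/2)\|f\|_2^2$. Choose $x_\lambda\in\lambda+U$ arbitrarily for $\lambda\in\Lambda_0\setminus F$. Since $\mathcal E_a(f)\le\kappa^{-1}\sum_{\lambda\in\Lambda}|f(x_\lambda)|^2$, we may take $A=4^{-a}\kappa c_0/2$.
\end{proof}

\section{Proof of the main result}

We first pass from finite-dimensional subspaces to $V$, keeping the constants uniform.

\begin{thm}\label{thm:uniform}
Assume (A.1), (A.2), (C.1) and (C.2), and let $0<\eta\le1$. Then there is $u\in U^\Lambda$ such that $X=\Lambda+u$ satisfies \eqref{eq:samp}. The set $U\subset B(0,\eta)$ and the constants $A,B$ depend only on $V,L,q,K,\varepsilon,\eta$.
\end{thm}

\begin{proof}
The upper bound follows from (A.1). Take finite-dimensional subspaces $H_1\subset H_2\subset\cdots$ whose union is dense in $V$. For each $f\in V$, the map $u\mapsto\sum_\lambda|f(\lambda+u_\lambda)|^2$ is continuous on the compact space $U^\Lambda$. So the sets of $u$ that satisfy Theorem \ref{thm:finite} for $H_j$ are closed, nonempty and decreasing in $j$. Any $u$ in their intersection gives the lower bound $A$ on $\bigcup_jH_j$, and hence on $V$.
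\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $\eta\le1$. Choose $D>d$ and $\varepsilon>0$ with $(1+2\varepsilon)D<D^-(\Lambda)$. For large $L$, conditions (C.1) and (C.2) hold with $q=DL^n$ and some $K$. Theorem \ref{thm:uniform} gives the first assertion. Applying it to $\Lambda+u$, for an arbitrary $u\in\ell^\infty$, shows that the sampling perturbations are dense. They form an open set by the second inequality in (A.1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:random}]
Assume $\eta\le1$ and fix $d<D_1<D_2<D$. Put $q=D_1L^n$ and $K=\lceil D_2L^n\rceil$. For large $L$ we have $K<DL^n$, condition (C.1) holds, and $K\ge(1+\varepsilon)q+1$ for some $\varepsilon>0$. In each cell of $\R^n$, discard or add points until exactly $K$ remain. Perturb the resulting family by Theorem \ref{thm:uniform}, and let $X$ consist of the points that come from cells meeting $C_{R+4}$. Then $\#X\le s$ for large $R$.

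The number $Z$ of random points in a cell contained in $C_R$ is binomial, with mean $sL^nR^{-n}>K$. Hence
\[
\mathbb E(K-Z)_+\le(\operatorname{Var}Z)^{1/2}\le2\sqrt{DL^n}\le\epsilon L^n/4
\]
if $L$ is large. Only $O(R^{n-1})$ other cells meet $C_{R+4}$. So the expected number of added points in $X$ is at most $\epsilon R^n/2$ for large $R$. Changing one random point changes this number by at most $1$. By the bounded differences inequality, it exceeds $\epsilon R^n$ with probability at most $e^{-cR^n}$.

The omitted points $x$ lie outside $C_{R+2}$. For $0<t\le1$, compare $|f(x)|$ with the minimum of $|f|$ on $B(x,t)$. By (A.1) and the bounded overlap of these balls, for $f\in V_{R,\delta}$,
\[
\sum_{x\text{ omitted}}|f(x)|^2\le Ct^2\|f\|_2^2+Ct^{-n}\int_{\R^n\setminus C_R}|f|^2\le C(t^2+t^{-n}\delta)\|f\|_2^2 .
\]
Choosing first $t$ and then $\delta$ small, we lose at most half of the lower bound.
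\end{proof}

\section{Interpolation of bandlimited functions}

For interpolation we follow the chains of Lemma \ref{lem:chain} in the opposite direction.

\begin{proof}[Proof of Theorem \ref{thm:interp}]
By the inequalities of Bernstein and Plancherel--P\'olya, the sampling operator on $\PW_S$ depends continuously on $u$ in the operator norm. This gives openness. For density it suffices, as before, to find one suitable $u$ with $\|u\|_\infty\le\eta$, for any given $0<\eta\le1$.

\emph{Step 1: atoms.} Choose finitely many disjoint closed cubes $W_l\subset S$, of common side $1/b$ and total volume greater than $D^+(\Lambda)$. Choose bumps $\chi_l$, equal to $1$ on $W_l$, with disjoint supports whose union $S_1$ lies in $S$. We work in $V=\PW_{S_1}$, with $\gamma=1/2$.

The \emph{atoms} are the functions $\check\chi_l(\cdot-z)$ with \emph{centres} $z\in b\Z^n$. Counted with multiplicity, the centres have density $\sum_l|W_l|$. So we can fix $L\in b\mathbb N$ and $\varepsilon>0$ such that every cell contains the same number $q$ of centres, and at most $q/(1+\varepsilon)$ points of $\Lambda$.

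The atoms have a biorthogonal system of translates of finitely many Schwartz functions. Their Fourier transforms are multiples of $\chi_l/\sum_k\chi_l(\cdot+k/b)^2$. Let $J\subset\Lambda$ be finite. Call $f$ \emph{adapted to $J$} if it is a combination of atoms centred in the cells that meet $J$, and its largest coefficient has modulus $1$. Then
\begin{equation}\label{eq:adapted}
\|f\|_\infty\ge c_1,\qquad|f(x)|\le Ce^{-\dist(x,J)^\gamma},
\end{equation}
with $c_1,C>0$ independent of $J$. So $|f|$ attains its maximum within a fixed distance $\rho$ of $J$. With $U$ from (A.2) for this $\rho$, there is $c_2>0$ such that
\begin{equation}\label{eq:seen}
\max_{J+U}|f|\ge c_2\qquad\text{for all $f$ adapted to $J$}.
\end{equation}

\emph{Step 2: approximate Lagrange functions.} Let $\Lambda_1\subset\Lambda$ be finite, and let $H$ be the span of the atoms centred in the cells that meet $\Lambda_1$. We claim that for every $\theta>0$ there is $\kappa>0$, independent of $\Lambda_1$, such that the Fekete configuration satisfies $\beta_\lambda\le\theta$ for all $\lambda\in\Lambda_1$.

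For a large integer $p$, put
\begin{gather*}
m=\tfrac12(1+\varepsilon)^p,\qquad\tau=m^{-2},\qquad w=p^{3/\gamma},\\
\Gamma=\theta^{-1}\tau^{-p}\Theta_p,\qquad\kappa=e^{-w^\gamma}.
\end{gather*}
Every ball of radius $pw$ then contains at most $m$ points of $\Lambda$.

Suppose that $\beta_{\lambda_0}>\theta$. Let $J_0=\{\lambda_0\}$. Obtain $J_{i+1}$ from $J_i$ by adding every $\mu\in\Lambda_1$ that has a $\tau$-successor in $J_i$ and satisfies $\dist(\mu,J_i)\le w$. Then $\#J_p\le m$, so $\#J_{i+1}<(1+\varepsilon)\#J_i$ for some $i<p$. By Lemma \ref{lem:chain},
\begin{equation}\label{eq:back}
|h(y)-h(x_\lambda)|\le\Gamma\|Th\|\qquad(h\in H,\ \lambda\in J_i,\ y\in\lambda+U).
\end{equation}

The cells that meet $J_i$ contain at least $(1+\varepsilon)\#J_i$ centres. Hence some $f$ adapted to $J_i$ vanishes at $x_\mu$ for all $\mu\in J_{i+1}$. Let $J'$ be the set of $\mu\in\Lambda_1\setminus J_{i+1}$ with $\dist(\mu,J_i)\le w$. It has at most $m$ elements. Put $h=f-\sum_{\mu\in J'}f(x_\mu)g_\mu$. Then $Th=\Pi\big(Tf-\sum_{\mu\in J'}f(x_\mu)e_\mu\big)$, and \eqref{eq:adapted} gives
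\[
\|Th\|^2\le\kappa\|f\|_2^2+\sum_{\dist(\mu,J_i)>w}|f(x_\mu)|^2\le Cme^{-w^\gamma}.
\]
No $\mu\in J'$ has a $\tau$-successor in $J_i$. So for $\lambda\in J_i$ and $y\in\lambda+U$, \eqref{eq:back} yields
\[
|f(y)|=|f(y)-f(x_\lambda)|\le Cm\tau+C\,\Gamma\sqrt m\,e^{-w^\gamma/2}.
\]
The right-hand side tends to $0$ as $p\to\infty$. For large $p$ this contradicts \eqref{eq:seen}, and the claim follows.

\emph{Step 3: localization.} Fix a Schwartz function $\zeta$ with $\zeta(0)=1$ and $S_1+\supp\widehat\zeta\subset S$. Put $G_\lambda=g_\lambda\,\zeta(\cdot-x_\lambda)\in\PW_S$. By \eqref{eq:beta},
\begin{align*}
|G_\lambda(x_\mu)-\delta_{\lambda\mu}|&\le\theta\,|\zeta(x_\mu-x_\lambda)|,\\
|G_\lambda(x)|&\le C_1\theta\kappa^{-1/2}|\zeta(x-x_\lambda)| .
\end{align*}
By Schur's test we can fix $\theta$, independently of $\Lambda_1$, so that the matrix $(G_\lambda(x_\mu))$ differs from the identity by at most $1/2$ in norm. The $G_\lambda$ also have a uniform Bessel bound. So every sequence on $\Lambda_1$ can be interpolated at the points $x_\lambda$ by a function in $\PW_S$, with a norm bound independent of $\Lambda_1$.

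Equivalently, the reproducing kernels of $\PW_S$ at these points have a lower Riesz bound independent of $\Lambda_1$. Exhaust $\Lambda$ by finite sets, and take a cluster point $u\in U^\Lambda$ of the corresponding configurations. The kernels at $\Lambda+u$ have the same lower Riesz bound, so $\Lambda+u$ is interpolating.
\end{proof}

\end{document}
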